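\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\pa{\partial}
\def\la{\lambda}
\def\sg{\sigma}
\def\dt{\delta}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\LL{\mathcal L}
\def\CC{\mathcal C}
\def\MM{\mathcal M}
\def\wt{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{A diffusion limit for Lebesgue distributed orbits\\ of separatrix-type maps with many rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
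We consider symplectic maps in which one pendulum-like degree of freedom drives $n$ heavy rotors. The class contains the stochastic pump model of Arnold diffusion and a simplified separatrix map on a closed layer. Let $r\ge3$ and let $n\ge C_*r^2$, with $C_*$ an absolute constant. For a prevalent $C^r$ coupling potential with zero mean in the pendulum phase, we prove that the actions converge to a nondegenerate diffusion process as the mass ratio tends to zero. This holds for every absolutely continuous distribution of initial conditions. The generator has divergence form and is given by a Green--Kubo formula. The potential is fixed and may be arbitrarily small, and no hyperbolicity is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Chirikov \cite{Chi} gave the name \emph{diffusion} to the instability found by Arnold \cite{Arn}. He expected that a cloud of initial conditions spreads in the actions according to a Fokker--Planck equation. Guardia, Kaloshin and Zhang \cite{GKZ} computed the separatrix map \cite{ZF,Tre} to second order as a step towards a proof. That program has produced diffusion limits for measures carried by invariant sets of zero volume.

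Chirikov's prediction, however, concerns Lebesgue measure. The obstacle is that the pendulum which drives the actions has a mixed phase space. A Lebesgue typical orbit does not stay on a horseshoe, and one does not know how its correlations decay.

Here we prove the prediction for Lebesgue measure in a class of model maps. Write $\T=\R/\Z$ and $\MM=\T^n\times\T^n\times\T\times\T$. Define $F_\eps:\MM\to\MM$ by
\begin{equation}\label{map}
\begin{aligned}
I^*&=I+\eps\,\pa_\vp V(\vp,q),&\qquad \vp^*&=\vp+I^*,\\
p^*&=p+\pa_qV(\vp,q),& q^*&=q+T(p^*).
\end{aligned}
\end{equation}
This map preserves Lebesgue measure and the form $\eps^{-1}dI\wedge d\vp+dp\wedge dq$. The variables $(I,\vp)$ describe $n$ rotors and $(p,q)$ describes the pendulum. The coupling acts in both directions, and its effect on the pendulum does not vanish with $\eps$. Informally, our main result (Theorem \ref{thm:main}) is the following.

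\begin{quote}
\emph{If $n$ is large compared with $r$, then for almost every $C^r$ potential $V$ with zero mean in $q$, and every absolutely continuous initial distribution, the path $t\mapsto I_{t/\eps^2}$ converges in law, as $\eps\to0$, to a nondegenerate diffusion process.}
\end{quote}

The only randomness in this statement is that of the initial condition.

\subsection{Two examples}

\emph{The stochastic pump.} For $T(p)=p$, \eqref{map} is the period map of
\[
H=\frac{\eps|J|^2}{2}+\frac{p^2}{2}-V(\vp,q)\sum_{k\in\Z}\dt(t-k),\qquad I=\eps J.
\]
If $V=K\cos2\pi q+V_1(\vp,q)$, this is a standard map coupled to rotors with moment of inertia $1/\eps$. It is a form of the stochastic pump model of Arnold diffusion \cite{Chi,LL}. The parameter $K$ is arbitrary. One can also replace $K\cos 2\pi q$ by an integrable potential of Suris \cite{Sur}. The uncoupled map is then a priori unstable: it is a product of rotors and an integrable discrete pendulum.

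\emph{The separatrix map.} Up to signs, constants and remainders, the formulas of \cite{GKZ} for the Arnold example are
\[
\eta^*=\eta+\eps\pa_\xi\Theta,\quad h^*=h+\eps\pa_\tau\Theta,\quad
\xi^*=\xi+\eta^*\log|w^*|,\quad \tau^*=\tau+\log|w^*|,
\]
where $w=h-|\eta|^2/2$ and $\Theta$ is the splitting potential. Put $w=\eps p$ and make three simplifications. Drop the terms $\eta\cdot\pa_\xi\Theta$ and $\eta\log|p|$, which are small for slow rotors. Ignore the dependence of $\Theta$ on $\eta$ and on the loop. Identify the two edges of the layer. After absorbing $\log\eps$ in the action and in the small parameter, one obtains \eqref{map} with
\[
T(p)=\Lambda_0\log|p|,\qquad |p|\le1/2,\quad \Lambda_0\ne0 .
\]
This derivation is only a motivation. We claim no conjugacy between \eqref{map} and the flow.

\subsection{The set up}

Fix an integer $r\ge3$. We use the following hypotheses. Both functions $T$ above satisfy the first two.
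\begin{itemize}
\item[\textbf{H1}] The map $T:\T\to\T$ is $C^1$ outside a nonempty finite set $\mathcal Z$, and $|T'(p)|\le C/\operatorname{dist}(p,\mathcal Z)$.
\item[\textbf{H2}] The image of Lebesgue measure under $T$ has a bounded density.
\item[\textbf{H3}] $V$ belongs to $C^r_0=\{V\in C^r(\T^n\times\T):\int V(\vp,q)\,dq=0\text{ for all }\vp\}$.
\end{itemize}
Hypothesis \textbf{H3} says that the rotors are forced only through the pendulum.

We write $x=(y,z)$, with $y=(I,\vp)$ and $z=(p,q)$. The average over $(\vp,z)$ at fixed $I$ is denoted by $\av{\cdot}$. On tori, $d$ is the sup distance and $\|I\|=d(I,0)$. Inequalities between symmetric matrices are inequalities of quadratic forms, and a scalar stands for a multiple of the identity.

\section{Stochastic behavior: earlier results}

Kaloshin, Zhang and Zhang \cite{KZZ} state Chirikov's prediction as a conjecture for Lebesgue measure in the generalized Arnold example. Using \cite{GKZ} and the analysis of random cylinder maps (see \cite{CGK}), they obtain a diffusion limit away from resonances, for Bernoulli measures on a normally hyperbolic lamination. Guardia, Kaloshin, Mart\'in and Rold\'an \cite{GKMR} obtain a result of this kind in the restricted three-body problem, under hypotheses checked numerically. These measures are singular. Marco and Sauzin \cite{MS} had earlier embedded random walks in specially built near-integrable systems.

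Capi\'nski and Gidea \cite{CG} realize any prescribed Brownian motion with drift, by selecting sets of initial conditions whose volume tends to zero with $\eps$. They single out as open the problem of finding the limit for a fixed set of positive measure. Theorem \ref{thm:main} solves this problem for the maps \eqref{map} with many rotors and a prevalent potential.

For absolutely continuous data, diffusion limits are known when the fast dynamics is uniformly hyperbolic; see Dolgopyat \cite{Dol}. The closest result for a mixed system is due to Blumenthal, De Simoi and Zhang \cite{BDZ}. They prove a central limit theorem for a standard map whose parameter grows like $\eps^{-\alpha}$, $\alpha>8$. For a fixed large parameter, positivity of the metric entropy was established only recently \cite{OAI,Sli}, and elliptic islands exist for a residual set of such parameters \cite{Dua}. Engel, Gkogkas and Kuehn \cite{EGK} treat fully coupled systems by adding a vanishing noise, under mixing assumptions on the fast flow. We assume neither mixing nor a large parameter. Instead we use the number of rotors.

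\section{The diffusion limit}

\subsection{Formulas for the generator}\label{sec:formulas}

The map $F_0$ preserves $I$. Define the Green--Kubo matrix
\begin{equation}\label{GK}
A(I)=\tfrac12\av{\pa_\vp V\otimes\pa_\vp V}+\sum_{k\ge1}\av{\pa_\vp V\otimes(\pa_\vp V\circ F_0^k)},
\end{equation}
where $(u\otimes v)_{ii'}=u_iv_{i'}$. Our bounds on $A$ deteriorate near rational vectors, and we measure this with an explicit weight. Put
\[
s=r+1,\qquad \dt_\ell=2^{-\ell},\qquad \sg_\ell=\dt_\ell^{\,s},\qquad \ell(k)=\lfloor(\log_2k)/(4s)\rfloor .
\]
Thus $k^{-1/(4s)}\le\dt_{\ell(k)}\le2k^{-1/(4s)}$. Call $I$ \emph{$(k,\ell)$-free} if $\|iI\|\ge2\dt_\ell$ for $1\le i\le k$. Let $k_*(I)$ be the least positive integer such that $I$ is $(k,\ell(k))$-free for all $k\ge k_*(I)$, and set $\Gamma=k_*^6$. The vectors that are not $(k,\ell(k))$-free have measure at most $Ck^{1-n/(4s)}$. We always have $n\ge600s$, so $\Gamma\in L^{24}(\T^n)$.

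Let $\la>0$ and $f\in L^\infty(\T^n)$. A \emph{weak solution} of $\la u-\dv(A\nabla u)=f$ is a function $u\in L^\infty\cap W^{1,1}$ with $\Gamma^{-1/2}\nabla u\in L^2$ such that
\begin{equation}\label{weak}
\int(\la uw+A\nabla u\cdot\nabla w)=\int fw
\quad\text{for all } w\in L^\infty\cap H^1\text{ with }\Gamma^{3/2}\nabla w\in L^2 .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_*$ with the following property. For $r\ge3$ and $n\ge C_*r^2$ there is a centered Gaussian measure $\gamma$ on $C^r_0$ such that, for every $T$ satisfying \textbf{H1}, \textbf{H2}, every $V_0\in C^r_0$ and $\gamma$-almost every $W$, the potential $V=V_0+W$ satisfies the following.
\begin{enumerate}
\item The series \eqref{GK} converges absolutely for almost every $I$, and for some $C=C(V,T)$,
\[
|A|\le C\Gamma,\qquad A+A^T\ge (C\Gamma)^{-1}.
\]
\item Problem \eqref{weak} has a unique weak solution $R_\la f$. The operators $R_\la$ extend to the resolvent of a strongly continuous Markov semigroup $e^{t\LL}$ on $L^2(\T^n)$, where
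\[
\LL=\dv(A\nabla),\qquad\text{and}\qquad \big\|e^{t\LL}f-{\textstyle\int} f\big\|_2\le Ct^{-1/2}\|f\|_\infty .
\]
\item Let $x_0$ have any absolutely continuous distribution $\mu$ on $\MM$. Let $I_k$ be the action of $F_\eps^k(x_0)$, interpolated linearly in $k$. As $\eps\to0$, the path $t\mapsto I_{t/\eps^2}$ converges in law in $C([0,\infty),\T^n)$. The limit is the Markov process with semigroup $e^{t\LL}$ whose initial law is the $I$-marginal of $\mu$.
\end{enumerate}
\end{theorem}

The same potentials satisfy the ergodic hypothesis in the limit.

\begin{theorem}\label{thm:erg}
In the setting of Theorem \ref{thm:main}, for $\gamma$-almost every $W$ and every $f\in L^1(\MM)$, the Birkhoff average $\lim_{k\to\infty}\frac1k\sum_{i<k}f\circ F_\eps^i$ tends to $\int f$ in $L^1(\MM)$ as $\eps\to0$.
\end{theorem}

Both theorems are proved in Section \ref{sec:final}.

\begin{remark}
Since $V_0$ is arbitrary, ``almost every'' is meant in the translation invariant sense of prevalence \cite{HSY}. The measure $\gamma$ charges every ball around the origin. Hence the good potentials are dense in $C^r_0$, and they include arbitrarily small perturbations of integrable maps.
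\end{remark}

\begin{remark}
The covariance of the limit is $A+A^T$. Its drift has components $\sum_i\pa_iA_{ii'}$, in the sense of distributions. So here the drift, which motivated the second order expansion of \cite{GKZ}, is determined by the correlations of the first order kicks. We do not claim that $A$ is smooth.

Items 2 and 3 show that $\eps^{-2}$ is the exact time scale of instability for typical orbits. In any fixed ball of initial conditions, the proportion of orbits that reach a given open set of actions before time $t\eps^{-2}$ tends to one as $\eps\to0$ and then $t\to\infty$. For small $t$ most actions barely move.
\end{remark}

\begin{remark}
We do not prove the conjecture of \cite{KZZ}, which concerns flows with one rotor. Our proof needs a compact layer, hypothesis \textbf{H3}, and finite smoothness with many rotors. Some relation between $r$ and $n$ is to be expected: for $r$ large compared with $n$ and $V$ small, one enters the domain of KAM theory. We have not optimized $C_*$.
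\end{remark}

\subsection{Main steps of the proof and structure of the paper}

We write $W=\sum_jW_j$, where $W_j$ has amplitude $\sg_j$ and correlation length $\dt_j$. Along an orbit, $W_j$ acts as independent noise until $\vp$ returns close to an earlier position. For given $\eps$ we treat \emph{one} level $j$ as noise and keep all the others fixed.
\begin{itemize}
\item Section \ref{sec:gauss} defines $W$, and Section \ref{sec:chains} introduces the resulting Markov chains. Noise of size $\sg$ mixes the pendulum in a time polynomial in $1/\sg$, whatever the rest of the potential is.
\item Section \ref{sec:GK} uses the other levels to bound the Green--Kubo matrices of these chains uniformly in $j$. It then constructs $\LL$.
\item Section \ref{sec:limit} proves the diffusion limit for the chain.
\item Section \ref{sec:returns} shows that close returns of $\vp$ are unlikely before time $\eps^{-3}$. This is the delicate step, because the pendulum acts back on the rotors. We find a time, roughly $\eps^{-2/3}$, at which $\vp$ is already random at scale $\dt_j$ but still follows a rigid rotation at a coarser scale.
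\item Section \ref{sec:final} passes from the chain to a single potential and to all small $\eps$.
\end{itemize}

Several tools are borrowed. Comparing motion in a frozen random field with a Markov process up to the first self-approach goes back to work on stochastic acceleration \cite{KP}; see \cite{Lef,EGH} for its use in high dimension. We also use perturbed test functions \cite{PSV}, Gordin's martingale decomposition \cite{Gor}, and a supersolution argument of the kind used for controlled martingales in \cite{AZ}.

\section{The Gaussian potential}\label{sec:gauss}

Fix $\psi\in C_c^\infty(-1,1)$ with $\sum_{i\in\Z}\psi(t-i)^2=1$. For $j\ge2$ consider the following functions on $\T$:
\[
\psi(2^jt-i)\cos(2\pi2^jt),\qquad \psi(2^jt-i)\sin(2\pi2^jt),\qquad i\bmod 2^j .
\]
Their squares sum to $1$, and the squares of their derivatives sum to at least $(2\pi/\dt_j)^2$. Let $\psi_{j,\alpha}$ be their $n$-fold tensor products. There are $(2/\dt_j)^n$ of them, each is supported in an open cube of side $2\dt_j$, and
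\[
\sum_\alpha\psi_{j,\alpha}^2=1,\qquad \sum_\alpha\nabla\psi_{j,\alpha}\otimes\nabla\psi_{j,\alpha}\ge(2\pi/\dt_j)^2 .
\]
Let $\xi_{j,\alpha}$ be independent standard Gaussian vectors in $\R^2$, and put
\[
W_j(\vp,q)=\frac{\sg_j}{2\pi}\sum_\alpha\psi_{j,\alpha}(\vp)\;\xi_{j,\alpha}\cdot(\cos2\pi q,\sin2\pi q),\qquad W=\sum_{j\ge2}W_j .
\]
By Borel--Cantelli, almost surely there is an integer $K_0\ge1$ with
\begin{equation}\label{box}
|\xi_{j,\alpha}|\le K_0\,j\qquad\text{for all } j,\alpha .
\end{equation}
Then $\|W_j\|_{C^r}\le CK_0\,j\dt_j$, so $W\in C_0^r$. We let $\gamma$ be the law of $W$.

It suffices to work on the event \eqref{box} with $K_0$ fixed. Constants $C,c>0$ may depend on $n,r,T,V_0,K_0$. In almost sure statements they may also depend on $W$. They never depend on the level, the time, $\eps$ or the point. The letter $a$ denotes \emph{absolute} positive exponents, which may change from line to line.

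For fixed $(\vp,q)$, rotation invariance of the $\xi_{j,\alpha}$ gives
\begin{equation}\label{kick}
\pa_qW_j=\sg_jZ,\qquad \pa_\vp W_j=\frac{\sg_j}{2\pi}\sum_\alpha\nabla\psi_{j,\alpha}(\vp)\,\eta_\alpha ,
\end{equation}
where $Z$ and the $\eta_\alpha$ are independent standard normal variables. This law does not depend on $q$. The covariance $\Sigma_j'(\vp)$ of $\pa_\vp W_j$ is at least $(\sg_j/\dt_j)^2$ and is bounded in $C^1$ uniformly in $j$. Kicks at angles $\vp$ that are at least $2\dt_j$ apart involve disjoint sets of coefficients.

We write $\E_\ell$ for the expectation over the coefficients of level $\ell$ alone. McDiarmid's inequality \cite{McD} states the following. If a real function $\Phi$ of independent variables changes by at most $b_\alpha$ when the $\alpha$-th variable is changed, then $\PP(|\Phi-\E\Phi|>t)\le2\exp(-2t^2/\sum b_\alpha^2)$.

\begin{lemma}\label{lem:conc}
Fix all levels except $\ell$. Let $\Omega$ be the event that level $\ell$ satisfies \eqref{box}. Let $\Phi$ be an $n\times n$ matrix function of level $\ell$, with $\E_\ell|\Phi|^2\le\dt_\ell^{-C}$ and with differences bounded by $b_\alpha$ on $\Omega$. Then for large $\ell$,
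\[
\PP\big(\Omega\cap\{|\Phi-\E_\ell\Phi|>t+e^{-\ell^2/10}\}\big)\le C\exp\big(-ct^2/\textstyle\sum b_\alpha^2\big).
\]
\end{lemma}

\begin{proof}
The coefficients remain independent given $\Omega$, so McDiarmid's inequality applies to each entry. We have $\PP(\Omega^c)\le C\dt_\ell^{-n}e^{-\ell^2/2}$. By Cauchy--Schwarz, the conditioning changes the mean by less than $e^{-\ell^2/10}$.
\end{proof}

We also need a crude continuity estimate. By a \emph{step} we mean a kick $(I,p)\mapsto(I,p)+\kappa(\vp,q)$ followed by the shear $(\vp,q)\mapsto(\vp+I,q+T(p))$. Every step preserves Lebesgue measure.

\begin{lemma}\label{lem:cont}
Consider two orbits of $k$ steps, the first with $C$-Lipschitz kicks. Suppose that their initial points and their kick functions differ by at most $e^{-k^2/2}$. Suppose also that $\operatorname{dist}(p_i,\mathcal Z)\ge k^{-10}$ along the first orbit. If $k$ is large, the orbits stay $e^{-k}$-close. If each $p_i$ is uniformly distributed, the condition on the $p_i$ fails with probability at most $Ck^{-9}$.
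\end{lemma}

\begin{proof}
By \textbf{H1}, the distances satisfy $d_{i+1}\le Ck^{10}(d_i+e^{-k^2/2})$ as long as $d_i\le e^{-k}$. The claim follows by induction. The last statement is a union bound.
\end{proof}

\section{The auxiliary chains}\label{sec:chains}

The \emph{data} of a chain are a potential $U\in C^3_0$, a number $\sg\in[0,1]$, and a centered random vector $\zeta(\vp)$ with covariance $\Sigma(\vp)$. We assume $\|U\|_{C^3}+\|\Sigma\|_{C^1}\le C$. Put $g=\pa_\vp U$ and $G=g+\zeta$. One step of the chain is
\[
I^*=I+\eps G,\qquad \vp^*=\vp+I^*,\qquad p^*=p+\pa_qU+\sg Z,\qquad q^*=q+T(p^*).
\]
Here $Z$ is standard normal and independent of $\zeta$, and both are sampled afresh at each step. Let $P$ be the transition operator. Let $Q$ be that of the \emph{frozen chain}, in which $\eps=0$. Both preserve Lebesgue measure, and so both are contractions of $L^2$ and $L^\infty$.

The \emph{level $j$ data} are $U=V-W_j$, $\sg=\sg_j$, and the vector $\zeta$ given by the second formula in \eqref{kick} with each $\eta_\alpha$ conditioned on $|\eta_\alpha|\le j$. For these data $|\zeta|\le C$ and $\Sigma=\Sigma_j\ge\sg_j^2$. The \emph{level $\infty$ data} are $U=V$, $\sg=0$, $\zeta=0$.

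\subsection{The frozen chain}

For $\bullet\in\{2,\infty\}$ and $i\le2$, let $\|f\|_{i,\bullet}$ be the sum of the $L^\bullet(\MM)$ norms of the $y$-derivatives of $f$ of order at most $i$. No regularity in $z$ is required.

\begin{lemma}\label{lem:mix}
Let $\sg>0$ and $k\ge1$. Then $\|Q^kf\|_{i,\bullet}\le C(k^2/\sg)^i\|f\|_{i,\bullet}$. If $\int f\,dz=0$ for every $y$, then
\[
\|Q^kf\|_{i,\bullet}\le C\sg^{-12}e^{-c\sg^2k}\|f\|_{i,\bullet}.
\]
\end{lemma}

\begin{proof}
On functions of $z$ define
\[
\mathsf K_\vp f=f(p+\pa_qU(\vp,q),q),\qquad \mathsf Nf=\E f(p+\sg Z,q),\qquad \mathsf Sf=f(p,q+T(p)).
\]
With $Q_\vp=\mathsf K_\vp\mathsf{NS}$ we have
\begin{equation}\label{product}
Q^kf(y,\cdot)=Q_\vp Q_{\vp+I}\cdots Q_{\vp+(k-1)I}\,f(I,\vp+kI,\cdot).
\end{equation}
The operators $\mathsf K_\vp$ and $\mathsf S$ are isometries, and $\mathsf K_\vp$ commutes with $\mathsf N$. Hence $Q_\vp Q_{\vp'}=\mathsf K_\vp(\mathsf{NSN})\mathsf K_{\vp'}\mathsf S$, and it suffices to study $\mathsf{NSN}$.

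Let $\Pi$ be the average over $p$. Then $\|\mathsf Nf\|_2^2\le\|f\|_2^2-c\sg^2\|(1-\Pi)f\|_2^2$. By \textbf{H2} and the Riemann--Lebesgue lemma,
\[
\vartheta=\sup_{l\in\Z\setminus\{0\}}\Big|\int e^{2\pi\mathrm i\,lT(p)}dp\Big|<1 .
\]
Let $f$ have mean zero and $\|f\|_2=1$. Then $\|\Pi\mathsf S\Pi f\|_2\le\vartheta\|\Pi f\|_2$. Put $u=\|(1-\Pi)f\|_2$ and $v=\|(1-\Pi)\mathsf{SN}f\|_2$. From $\mathsf{SN}f=\mathsf S\Pi f+\mathsf{SN}(1-\Pi)f$ we get $v\ge\sqrt{(1-\vartheta^2)(1-u^2)}-u$, so $u^2+v^2\ge c$. Therefore $\|\mathsf{NSN}f\|_2^2\le1-c\sg^2$.

The density of $\sg Z$ modulo $1$ is at most $C/\sg$. With \textbf{H2} this gives $\|\mathsf{NSN}f\|_\infty\le C\sg^{-2}\|f\|_1$. So on functions of mean zero, a product of $k$ operators $Q_\vp$ has norm at most $C\sg^{-2}e^{-c\sg^2k}$, in $L^2$ and in $L^\infty$.

Differentiating the Gaussian density shows that $\pa_\vp^iQ_\vp$ has norm at most $C\sg^{-i}$ for $i\le2$. These derivatives also map functions of mean zero to functions of mean zero. Now apply the Leibniz rule to \eqref{product}. Each $y$-derivative costs a factor $Ck^2/\sg$, which proves the first bound. Every term keeps a run of at least $(k-2)/3$ undifferentiated factors. Since $k^4e^{-c\sg^2k}\le C\sg^{-8}$, the second bound follows.
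\end{proof}

Define the correlations
\[
\CC_0(y)=\int g\otimes g\,dz+\Sigma(\vp),\qquad \CC_k(y)=\int g\otimes Q^kg\,dz\quad(k\ge1).
\]
Let $S_k(y)$ be the covariance of $G_0+\dots+G_{k-1}$ in the frozen chain started at $y$ with $z$ uniform:
\begin{equation}\label{Sk}
S_k(y)=\sum_{0\le i<k}\CC_0(I,\vp+iI)+\sum_{0\le i<i'<k}(\CC_{i'-i}+\CC_{i'-i}^T)(I,\vp+iI).
\end{equation}
In the frozen chain the $\zeta_i$ are independent of the motion of $z$, so
\begin{equation}\label{Slower}
S_k(y)\ge\sum_{i<k}\Sigma(\vp+iI).
\end{equation}
Since $U\in C_0^3$, we have $\int g\,dz=0$. For $\sg>0$, Lemma \ref{lem:mix} therefore gives
\begin{equation}\label{Supper}
|\CC_k|\le C\sg^{-12}e^{-c\sg^2k},\qquad |S_k|+|\pa_\vp S_k|+k^{-1}|\pa_IS_k|\le Ck\sg^{-14}.
\end{equation}

\begin{lemma}\label{lem:anneal}
Let $2\le j\le\infty$ and let $\ell\ne j$ be a finite level. Let $\CC^j_i$, $S^j_k$ refer to the level $j$ data. Let $\wt\CC_i$, $\wt S_k$ refer to the data
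\[
\wt U=U-W_\ell,\qquad \wt\sg=(\sg^2+\sg_\ell^2)^{1/2},\qquad \wt\Sigma=\Sigma+\Sigma'_\ell .
\]
If $I$ is $(k,\ell)$-free, then $\E_\ell\CC^j_i(y)=\wt\CC_i(y)$ for $i\le k$, and $\E_\ell S^j_k(y)=\wt S_k(y)$. For every $y$ we have $\wt S_k(y)\ge k\sg_\ell^2$.
\end{lemma}

\begin{proof}
The angles $\vp+iI$, $0\le i\le k$, involve disjoint sets of level $\ell$ coefficients. The phase $q_i$ is determined by the earlier steps. So, given the past, the kick of $W_\ell$ at step $i$ has the law \eqref{kick}. This is the frozen chain with the stated data. The lower bound is \eqref{Slower}.
\end{proof}

\subsection{The chain with moving actions}

Take the level $j$ data with $j<\infty$. We have
\[
Pf(x)=\E f(I+\eps G,\vp+I+\eps G,z^*),\qquad Qf(x)=\E f(I,\vp+I,z^*).
\]
The variable $z^*$ depends on neither $I$ nor $\zeta$. Expand in $\eps$ with integral remainder. The maps with intermediate values of $\eps$ also preserve Lebesgue measure, so
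\begin{equation}\label{taylor}
\|(P-Q)f\|_\bullet\le C\eps\|f\|_{1,\bullet},\qquad
\|(P-Q)f-\eps\,g\cdot\nabla_IQf\|_2\le C\eps^2\|f\|_{2,2}.
\end{equation}
The identity $P^k-Q^k=\sum_{i<k}P^i(P-Q)Q^{k-1-i}$ and Lemma \ref{lem:mix} give
\begin{equation}\label{PQ}
\|(P^k-Q^k)f\|_\bullet\le C\eps k^3\sg^{-1}\|f\|_{1,\bullet}.
\end{equation}
Define the corrector $\chi=\sum_{k\ge0}Q^kg$. Then $\chi-Q\chi=g$ and $\|\chi\|_{2,\infty}\le C\sg^{-14}$. The variables $\Delta_k=\zeta_k+\chi(x_{k+1})-P\chi(x_k)$ are martingale differences with $|\Delta_k|\le C\sg^{-a}$. By \eqref{taylor},
\begin{equation}\label{gordin}
G_k=\Delta_k+\chi(x_k)-\chi(x_{k+1})+O(\eps\sg^{-a}).
\end{equation}
We shall use Freedman's inequality \cite{Fre}, one coordinate at a time. If a real martingale starting at $0$ has increments bounded by $b$ and total conditional variance at most $v$, then its maximal modulus exceeds $t$ with probability at most $2\exp(-t^2/(2v+2bt))$.

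\section{The Green--Kubo matrix and the limit operator}\label{sec:GK}

\subsection{Bounds uniform in the level}

\begin{proposition}\label{prop:GK}
Almost surely there is $k_0$ such that, for all $k\ge k_0$, all $2\le j\le\infty$ and all $(k,\ell(k))$-free $I$,
\[
|\av{\CC_k^j}(I)|\le k^{-3},\qquad \av{S_k^j}(I)\ge k^{1/3}.
\]
\end{proposition}

\begin{proof}
Let $k$ be large and $\ell=\ell(k)$, so that $\sg_\ell\ge k^{-1/4}$. In the set of $(k,\ell)$-free vectors choose an $e^{-k^2}$-net with at most $Ce^{nk^2}$ points. Take $I$ in this net, $0\le i\le k$, and $j\in\{2,\dots,k^2\}\cup\{\infty\}$ with $j\ne\ell$.

The coefficient $\xi_{\ell,\alpha}$ affects $\CC_i^j(I,\vp)$ only if one of the angles $\vp,\dots,\vp+kI$ lies in the support of $\psi_{\ell,\alpha}$. So $\av{\CC_i^j}(I)$ has differences $b_\alpha\le Ck\dt_\ell^n$, and $\sum b_\alpha^2\le Ck^2\dt_\ell^n$. By Lemmas \ref{lem:conc} and \ref{lem:anneal},
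\[
|\av{\CC_i^j}(I)-\av{\wt\CC_i}(I)|\le2k^{-4},
\]
except with probability $C\exp(-ck^{-10}\dt_\ell^{-n})\le e^{-k^3}$. By Borel--Cantelli, almost surely this holds for all large $k$ and all such $I,i,j$. Now \eqref{Sk}, \eqref{Supper} and Lemma \ref{lem:anneal} give
\[
|\av{\CC_k^j}(I)|\le3k^{-4},\qquad \av{S_k^j}(I)\ge k^{1/2}-1 .
\]
For $j=\ell$ these inequalities follow directly from \eqref{Slower} and \eqref{Supper}.

By Lemma \ref{lem:cont}, moving $I$ by $e^{-k^2}$ changes each $\av{\CC_i^j}$, $i\le k$, by $O(k^{-9})$. So does replacing a level $j>k^2$ by $\infty$. Indeed, the kicks then differ by at most $e^{-k^2/2}$, except on a set of noises of probability $O(k^{-9})$. This extends the bounds to all the required $I$ and $j$.
\end{proof}

Put $A_j=\frac12\av{\CC^j_0}+\sum_{k\ge1}\av{\CC^j_k}$, so that $A_\infty=A$.

\begin{corollary}\label{cor:A}
Almost surely, $|A_j|\le C\Gamma$ and $A_j+A_j^T\ge c\,\Gamma^{-1}$ for all $j\le\infty$, and $A_j\to A$ almost everywhere. For finite $j$ we also have $\|A_j\|_{C^2}\le C\sg_j^{-a}$ and $A_j+A_j^T\ge\sg_j^2$.
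\end{corollary}

\begin{proof}
Let $k_1=\max(k_0,k_*(I))$. All correlations are bounded by $C$, and by $k^{-3}$ when $k\ge k_1$. Hence the series converge absolutely, $|A_j|\le Ck_1$, and $\sum_ii\,|\av{\CC_i^j}|\le Ck_1^2$. By \eqref{Sk},
\begin{equation}\label{AS}
k(A_j+A_j^T)=\av{S_k^j}+\sum_{i\ge1}\min(i,k)\,\av{\CC^j_i+(\CC_i^j)^T}.
\end{equation}
For $k\ge k_1$ the right side is at least $k^{1/3}-Ck_1^2$. Taking for $k$ a large multiple of $k_1^6$ gives the lower bound.

For fixed $i$, the last step of the previous proof shows that $\av{\CC_i^j}\to\av{\CC_i^\infty}$. Dominated convergence gives $A_j\to A$. The $C^2$ bound follows from Lemma \ref{lem:mix}. The last bound follows from \eqref{Slower} by letting $k\to\infty$ in \eqref{AS}.
\end{proof}

This proves item 1 of Theorem \ref{thm:main}. Until the end of Section \ref{sec:limit} we fix a $W$ for which Corollary \ref{cor:A} holds.

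\subsection{The limit semigroup}

For finite $j$ the operator $\LL_j=\dv(A_j\nabla)$ is uniformly elliptic with $C^2$ coefficients. It generates a Markov semigroup that preserves Lebesgue measure. Put $R^j_\la=(\la-\LL_j)^{-1}$.

Suppose that $\la u-\LL_ju=f$ and that $\theta$ is a cutoff with $f\theta=0$. Test the equation against $u\theta^2$ and absorb the term containing $\nabla u$. By Corollary \ref{cor:A},
\begin{equation}\label{cacc}
\la\int u^2\theta^2\le C\int\Gamma^3u^2|\nabla\theta|^2 .
\end{equation}
The same holds for weak solutions of \eqref{weak} whenever $u\theta^2$ is an admissible test function.

\begin{proposition}\label{prop:L}
Item 2 of Theorem \ref{thm:main} holds, and $R^j_\la\to R_\la$ strongly in $L^2$.
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Set
\[
\beta_k(I)=\sum_{i=1}^k\Big(2-\frac{\|iI\|}{2\dt_{\ell(k)}}\Big)_+,\qquad \theta_k=\Big(1-\sum_{k'\ge k}\beta_{k'}\Big)_+ .
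\]
We have $\|\beta_k\|_{H^1}\le Ck^2\dt_{\ell(k)}^{n/2-1}\le Ck^{-20}$, so $\|1-\theta_k\|_{H^1}\le Ck^{-19}$. Also $\beta_k\ge1$ at vectors that are not $(k,\ell(k))$-free. Hence $\Gamma\le k^6$ where $\theta_k>0$. Let $u$ be a weak solution with $f=0$. Then $u\theta_k^2$ is admissible, and \eqref{cacc} gives $\la\int u^2\theta_k^2\le C\|u\|_\infty^2k^{18-38}$. Letting $k\to\infty$ gives $u=0$.

\emph{Existence.} Let $f$ be bounded and $u_j=R^j_\la f$. Then $\|u_j\|_\infty\le\|f\|_\infty/\la$, and $\int\Gamma^{-1}|\nabla u_j|^2$ is bounded. As $\Gamma\in L^1$, the $u_j$ are bounded in $W^{1,1}$. Along a subsequence, $u_j\to u$ in $L^1$ and hence in $L^2$, and $\Gamma^{-1/2}\nabla u_j\to\Gamma^{-1/2}\nabla u$ weakly in $L^2$. For admissible $w$, dominated convergence gives $\Gamma^{1/2}A_j^T\nabla w\to\Gamma^{1/2}A^T\nabla w$ in $L^2$. So $u$ solves \eqref{weak}. By uniqueness the whole sequence converges. Since $\|\la R^j_\la\|\le1$, the convergence extends to all $f\in L^2$.

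\emph{The semigroup.} For smooth $f$ let $u=\la R^j_\la f$. Testing against $u-f$ gives $\la\|u-f\|_2^2\le C\int\Gamma^3|\nabla f|^2$. Thus $\la R_\la f\to f$ as $\la\to\infty$. By the resolvent identity the $R_\la$ have a common range, which is therefore dense.

The Trotter--Kato theorem \cite[Theorem III.4.9]{EN} says that if the resolvents of contraction semigroups converge strongly to an operator with dense range, then the limit is the resolvent of a strongly continuous contraction semigroup, and the semigroups converge strongly. This defines $e^{t\LL}$, and the Markov property passes to the limit.

Finally let $\int f=0$ and $u=e^{t\LL_j}f$. By the Poincar\'e inequality in $L^1$,
\[
\|u\|_2^2\le\|f\|_\infty\|u\|_1\le C\|f\|_\infty\Big(\int\Gamma^{-1}|\nabla u|^2\Big)^{1/2}.
\]
Hence $\frac d{dt}\|u\|_2^2\le-c\|u\|_2^4/\|f\|_\infty^2$. This gives the stated decay, uniformly in $j$.
\end{proof}

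\begin{lemma}\label{lem:moment}
For $\la\ge1$ let $\varpi$ be the probability measure on $\T^n\times\T^n$ defined by
\[
\int f_1(I)f_2(I')\,d\varpi=\int f_1\,\la R_\la^jf_2 .
\]
Then $\int d(I,I')^6d\varpi\le C\la^{-3/2}$, uniformly in $j$.
\end{lemma}

\begin{proof}
Let $\la^{-1/2}\le\rho\le1$. Let $J$ be a slab on which one coordinate ranges over an interval of length $\rho$. Put $u=\la R^j_\la1_J\in[0,1]$ and $e_i=\int_{d(I,J)\ge i\rho}u^2$. Apply \eqref{cacc} with a cutoff that rises from $0$ to $1$ between the distances $i\rho$ and $(i+1)\rho$ from $J$. By H\"older's inequality,
\[
e_{i+1}\le C(\la\rho^2)^{-1}\|\Gamma^3\|_8\,e_i^{7/8}.
\]
Since $e_0\le1$, four iterations give $e_4\le C(\la\rho^2)^{-3}$. Hence $\int_{d(I,J)\ge4\rho}u\le C(\la\rho^2)^{-3/2}$. Summing over $C/\rho$ slabs, we get $\varpi\{d\ge5\rho\}\le C\rho^{-4}\la^{-3/2}$. For $\rho<\la^{-1/2}$ this bound is trivial. Integrate it against $\rho^5d\rho$.
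\end{proof}

\section{The diffusion limit for the auxiliary chain}\label{sec:limit}

We now tie the level to $\eps$. Given a small $\eps$, choose $j$ so that
\[
\eps\in E_j=(\sg_{j+1}^B,\sg_j^B],
\]
and write $\sg=\sg_j$, $\dt=\dt_j$. Thus $\eps\asymp\sg^B$. Only finitely many absolute exponents $a$ occur in the paper, and none depends on $B$. We fix the absolute constant $B$ so large that each factor $\sg^{-a}$ is at most $\eps^{-1/100}$. The same then holds for $\dt^{-a}$. The assumption on the dimension is
\begin{equation}\label{dim}
n\ge3300\,Bs^2 .
\end{equation}
It follows from $n\ge C_*r^2$ with $C_*=6000B$. From now on $x_k$ is the level $j$ chain, and $\LL^\eps=\eps^{-2}(P-1)$.

\begin{lemma}\label{lem:aver}
Let $m_0=\lfloor\eps^{-1/5}\rfloor$. If $\av f=0$ for every $I$, then
\[
\Big\|\sum_{i=1}^kP^if\Big\|_2\le Cm_0^{2/3}\|f\|_{1,2}\qquad\text{for }k\le m_0 .
\]
\end{lemma}

\begin{proof}
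By \eqref{PQ} we may replace $P$ by $Q$. Let $\bar f=\int f\,dz$. By Lemma \ref{lem:mix}, $f-\bar f$ contributes at most $C\sg^{-a}\|f\|_2$. Expand $\bar f=\sum_{l\ne0}f_l(I)e^{2\pi\mathrm i\,l\cdot\vp}$. Since $Q^i\bar f=\bar f(I,\vp+iI)$, an integration by parts in $I$ gives
\[
\Big|\int\bar f\,Q^i\bar f\Big|=\Big|\sum_{l\ne0}\int|f_l(I)|^2e^{2\pi\mathrm i\,(il)\cdot I}dI\Big|\le\frac Ci\|f\|_{1,2}^2 .
\]
The operator $Q$ is an isometry on functions of $y$. Hence $\|\sum_{i\le k}Q^i\bar f\|_2^2\le Ck\log(2k)\|f\|_{1,2}^2$.
\end{proof}

\begin{lemma}\label{lem:res}
For each trigonometric polynomial $f(I)$ and all $1\le\la\le\eps^{-1/2}$,
\[
\la\,\|(\la-\LL^\eps)^{-1}f-R^j_\la f\|_2\le C(f)\,\eps^{1/20}.
\]
\end{lemma}

\begin{proof}
Let $u=R^j_\la f$. Apply the energy estimate to the equation for $u$ and to its derivatives of order one and two. By the last sentence of Corollary \ref{cor:A}, $\|u\|_{H^3}\le C\sg^{-a}$.

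All errors below are in $L^2(\MM)$. Taylor's formula and \eqref{taylor} give
\begin{align*}
(P-1)u&=\eps\,g\cdot\nabla u+\tfrac{\eps^2}2(g\otimes g+\Sigma):\nabla^2u+O(\eps^3\sg^{-a}),\\
(P-1)(\chi\cdot\nabla u)&=-g\cdot\nabla u+\eps\,g\cdot\nabla_I(Q\chi\cdot\nabla u)+O(\eps^2\sg^{-a}).
\end{align*}
Thus $\LL^\eps(u+\eps\chi\cdot\nabla u)=\Psi+O(\eps\sg^{-a})$, where
\[
\Psi=\tfrac12(g\otimes g+\Sigma):\nabla^2u+g\cdot\nabla_I(Q\chi\cdot\nabla u),\qquad \|\Psi\|_{1,2}\le C\sg^{-a}.
\]
Neither $g$ nor $\Sigma$ depends on $I$. Therefore
\[
\av\Psi=\dv\Big(\big[\tfrac12\av{g\otimes g+\Sigma}+\av{g\otimes Q\chi}\big]\nabla u\Big)=\LL_ju .
\]
Put $\Psi_0=\Psi-\av\Psi$ and $v=\sum_{0\le i<m_0}(1-i/m_0)P^i\Psi_0$. By Lemma \ref{lem:aver},
\[
(P-1)v=-\Psi_0+\frac1{m_0}\sum_{i=1}^{m_0}P^i\Psi_0=-\Psi_0+O(\eps^{1/15}\sg^{-a}).
\]
So $w=u+\eps\chi\cdot\nabla u+\eps^2v$ satisfies
\[
w=u+O(\eps\sg^{-a}),\qquad \LL^\eps w=\LL_ju+O(\eps^{1/15}\sg^{-a}).
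\]
Hence $(\la-\LL^\eps)w=f+O(\eps^{1/20})$. Apply the contraction $\la(\la-\LL^\eps)^{-1}$ to this identity.
\end{proof}

\begin{proposition}\label{prop:chain}
Item 3 of Theorem \ref{thm:main} holds for the chain $x_k$ in place of $F^k_\eps(x_0)$. Moreover, let $N=\lfloor\sg^{-3B}\rfloor\asymp\eps^{-3}$ and let $x_0$ be uniform. Then for smooth $f$ on $\MM$,
\[
\E\Big|\frac1N\sum_{k<N}f(x_k)-\int f\Big|\longrightarrow0\qquad\text{as }\eps\to0 .
\]
\end{proposition}

\begin{proof}
\emph{Finite-dimensional distributions.} We use the following theorem of Kurtz \cite[Theorem 1.6.5]{EK}. Suppose that for each $u$ in a core of $\LL$ there are $w_\eps\to u$ with $\LL^\eps w_\eps\to\LL u$ in $L^2(\MM)$. Then $P^{\lfloor t/\eps^2\rfloor}f\to e^{t\LL}f$ in $L^2(\MM)$ for every $f\in L^2(\T^n)$, locally uniformly in $t$.

The functions $u=R_1f$, with $f$ a trigonometric polynomial, form a core. By Lemma \ref{lem:res} and Proposition \ref{prop:L} we can take $w_\eps=(1-\LL^\eps)^{-1}f$. The Markov property now gives convergence of the finite-dimensional distributions for bounded initial densities. The general case follows by approximation in $L^1$.

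\emph{Tightness.} It suffices to treat uniform $x_0$. Let $\omega(k)=(\E\,d(I_0,I_k)^6)^{1/6}$. Suppose that $\eps^{1/30}\le k\eps^2\le1$ and put $\la=(k\eps^2)^{-1}$. Then
\[
\la(\la-\LL^\eps)^{-1}=\sum_{i\ge0}\frac1{k+1}\Big(\frac k{k+1}\Big)^iP^i .
\]
The function $d(I,I')^6$ is comparable to the trigonometric polynomial $\sum_l\sin^6\pi(I^{(l)}-I'^{(l)})$, where $l$ runs over the coordinates. Lemmas \ref{lem:moment} and \ref{lem:res} therefore give
\[
\frac1k\sum_{i<2k}\omega(i)^6\le C(\la^{-3/2}+\eps^{1/20})\le C(k\eps^2)^{3/2}.
\]
By stationarity, $\omega(k)\le\omega(i)+\omega(k+i)$. Averaging over $i<k$ yields $\omega(k)^6\le C(k\eps^2)^{3/2}$.

Let $k_2=\lceil\eps^{1/30-2}\rceil$ and embed $\T^n$ in $\mathbb C^n$. By Kolmogorov's criterion, the rescaled polygonal paths through the points $I_{ik_2}$ form a tight family. By \eqref{gordin} and Freedman's inequality, the action oscillates by more than $\eps^{1/120}$ during $k_2$ steps with probability at most $C\exp(-c\sg^a\eps^{-1/60})$. This is smaller than any power of $\eps$. So the true paths are uniformly close to the polygonal ones in probability, and they are tight too.

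\emph{Time averages.} Split $f=(f-\av f)+\av f$. By stationarity and Lemma \ref{lem:aver}, the average of the first term over $m_0$ steps tends to $0$ in mean square. Consider the average of $\av f(I_k)-\int f$ over $t\eps^{-2}$ steps. Its mean square tends to the corresponding quantity for the diffusion, which is $O(t^{-1/2})$ by Proposition \ref{prop:L}. Cut $[0,N)$ into blocks of these lengths, let $\eps\to0$, and then let $t\to\infty$.
\end{proof}

\section{Absence of close returns}\label{sec:returns}

\begin{proposition}\label{prop:ret}
For almost every $W$ and all small $\eps$, the chain with uniform $x_0$ satisfies
\[
\PP\big(d(\vp_k,\vp_{k'})<2\dt\ \text{ for some } 0\le k<k'\le N\big)\le C\eps^4 .
\]
\end{proposition}

The proof uses a coarser level $\ell$, a block length $h$, and a window of $m=Kh$ steps:
\[
\ell=\Big\lfloor\frac j{300s}\Big\rfloor,\qquad h=\lceil\sg^{-B/10}\rceil\asymp\eps^{-1/10},\qquad
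K=\Big\lceil\frac{\dt^{1/3}\eps^{-2/3}}h\Big\rceil .
\]
These choices give
\begin{equation}\label{scales}
\sg_\ell\ge\dt^{1/300},\qquad \dt_\ell\asymp\dt^{1/(300s)},\qquad \eps m^{3/2}\asymp\dt^{1/2},\qquad \eps mh=o(\dt\,\eps^{1/5}).
\end{equation}
Let $\wt S_h$ be as in Lemma \ref{lem:anneal}, for this $j$ and $\ell$. By that lemma and \eqref{Supper},
\begin{equation}\label{tildeS}
\wt S_h\ge h\dt^{1/150},\qquad |\wt S_h|+|\pa_\vp\wt S_h|+h^{-1}|\pa_I\wt S_h|\le Ch\dt^{-1/20}.
\end{equation}
These bounds involve only a small power of $\dt$, whereas the a priori bounds for the level $j$ chain involve $\sg^{-a}$. We first show that the level $j$ chain inherits them.

\subsection{The covariance of a block}

\begin{lemma}\label{lem:block}
For almost every $W$, all small $\eps$, and every $x=(y,z)$ whose action is $(h,\ell)$-free, the chain started at $x$ satisfies
\[
\operatorname{Cov}(\Delta_0+\dots+\Delta_{h-1})=\wt S_h(y)+O(\dt h).
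\]
\end{lemma}

\begin{proof}
\emph{Step 1: $S^j_h=\wt S_h+O(\dt h)$.} Fix $y$ with $(h,\ell)$-free action. At most $Ch$ coefficients of level $\ell$ enter \eqref{Sk}, and each is seen at only one step $i''$. Changing it affects only the terms with $i\le i''\le i'$. By \eqref{Supper} for the level $j$ data, these terms add up to at most $C\sg^{-a}$. Lemmas \ref{lem:conc} and \ref{lem:anneal} give $|S_h^j(y)-\wt S_h(y)|\le\dt h$, except with probability
\[
C\exp(-c\dt^2h\sg^a)\le C\exp(-ch^{1/2}).
\]
Both functions of $y$ are Lipschitz with constant $Ch^2\sg^{-a}$. So it suffices to check the bound on an $h^{-3}$-net of the set of such $y$, which has at most $Ch^{6n}$ points. These events depend on $\eps$ only through $j$, and Borel--Cantelli applies.

\emph{Step 2: the covariance is $S_h^j(y)+O(\dt h)$.} Put
\[
\Lambda=\Sigma+Q(\chi\otimes\chi)-Q\chi\otimes Q\chi .
\]
This is the conditional covariance of $\Delta_0$ in the frozen chain, and $\|\Lambda\|_{1,\infty}\le C\sg^{-a}$. Passing from $\eps$ to $0$ with the same noise changes $\chi(x_1)$ by $O(\eps\sg^{-a})$. So in the true chain the conditional covariance of $\Delta_0$ is $\Lambda+O(\eps\sg^{-a})$. By \eqref{PQ} and Lemma \ref{lem:mix}, the covariance in the statement equals
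\[
\sum_{i<h}Q^i\Lambda(x)+O(\eps h^4\sg^{-a})=\int\sum_{i<h}Q^i\Lambda(y,z')\,dz'+O(\sg^{-a}).
\]
The integral is the covariance of $\sum_{i<h}\Delta_i$ in the frozen chain with uniform $z$. By \eqref{gordin}, this sum differs from $\sum_{i<h}G_i$ by $O(\sg^{-a})$. Hence the integral is $S^j_h(y)+O(\sg^{-a}h^{1/2})$, and the error is $O(\dt h)$.
\end{proof}

\subsection{One window}

Let
\[
\mathcal G=\{I:\ \|kI\|\ge3\dt_\ell\ \text{ for }1\le k\le m\}.
\]
By \eqref{dim} and \eqref{scales}, its complement has measure at most $\sg^{-B}(6\dt_\ell)^n\le C\eps^{10}$.

\begin{lemma}\label{lem:window}
Assume the conclusion of Lemma \ref{lem:block}. Start the chain at any point with $I_0\in\mathcal G$. Then:
\begin{enumerate}
\item with probability at least $1-\eps^{10}$, we have $d(\vp_k,\vp_0)\ge2\dt$ for all $1\le k\le m$;
\item $\PP(d(\vp_m,\vp')<2\dt)\le C\eps^{10}$ for every $\vp'\in\T^n$.
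\end{enumerate}
\end{lemma}

\begin{proof}
We have $\vp_k=\vp_0+kI_0+\Xi_k$, where
\[
\Xi_k=\eps\sum_{k'=1}^k\sum_{i<k'}G_i\in\R^n .
\]
For $0\le\nu<K$ let $Y_\nu=\sum_{\nu h\le i<(\nu+1)h}\Delta_i$. These are martingale differences. By \eqref{gordin} and $|G_i|\le C$,
\begin{equation}\label{blocks}
|Y_\nu|\le Ch,\qquad \sum_{i<k}G_i=\sum_{\nu<k/h}Y_\nu+O(h)\qquad(k\le m).
\end{equation}
During the window the action moves by at most $C\eps m$, so it stays $(h,\ell)$-free by \eqref{scales}. By Lemma \ref{lem:block}, the conditional covariance of $Y_\nu$ is
\begin{equation}\label{cov}
\wt S_h(y_{\nu h})+O(\dt h)\le Ch\dt^{-1/20}.
\end{equation}
By Freedman's inequality, all partial sums of the $Y_\nu$ are at most $m^{1/2}\dt^{-1/10}$, except with probability $C\exp(-c\dt^{-3/20})\le\eps^{10}$. Outside this event,
\begin{equation}\label{rigid}
\max_{k\le m}|\Xi_k|\le C\eps m^{3/2}\dt^{-1/10}\le\dt^{1/3}.
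\end{equation}
Then $d(\vp_k,\vp_0)\ge3\dt_\ell-\dt^{1/3}\ge2\dt$. This proves item 1.

For item 2 put
\[
c_\nu=\frac{\eps h(K-\nu)}\dt,\qquad X_\nu=c_\nu Y_\nu,\qquad D_\nu=c_\nu^2\,\wt S_h(I_0,\vp_0+\nu hI_0).
\]
The matrices $D_\nu$ are deterministic. By \eqref{scales}, \eqref{tildeS} and \eqref{blocks},
\[
\frac{\Xi_m}\dt=\sum_\nu X_\nu+o(1),\qquad |X_\nu|\le\eps^{1/5},\qquad D_\nu\le\eps^{2/5},
\]
and
\[
\sum_\nu D_\nu\ge c\,\eps^2m^3\dt^{-2}\dt^{1/150}\ge\dt^{-1/2}.
\]
Let $\Omega_\nu$ be the event that $|\Xi_k|\le\dt^{1/3}$ for all $k\le\nu h$. It is determined at the start of block $\nu$. On $\Omega_\nu$, the Lipschitz bounds \eqref{tildeS} show that \eqref{cov} differs from $\wt S_h(I_0,\vp_0+\nu hI_0)$ by $O(h\dt^{1/4})$. This is much smaller than the lower bound $h\dt^{1/150}$. So on $\Omega_\nu$ the conditional covariance of $X_\nu$ lies between $\frac12D_\nu$ and $\frac32D_\nu$.

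If \eqref{rigid} holds and $d(\vp_m,\vp')<2\dt$, then $\sum X_\nu$ lies in a fixed ball of radius $C$. By Lemma \ref{lem:ball} and \eqref{dim}, this has probability at most
\[
C\big(\dt^{n/32}+K\exp(-c\eps^{-1/5})\big)\le C\eps^{10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ret}]
Fix $k<k'$. By stationarity, the action at any given time lies outside $\mathcal G$ with probability at most $C\eps^{10}$. If $k'-k\le m$, apply item 1 of Lemma \ref{lem:window} from time $k$. Otherwise condition on the past up to time $k'-m$ and apply item 2 with $\vp'=\vp_k$. In both cases $\PP(d(\vp_k,\vp_{k'})<2\dt)\le C\eps^{10}$. There are at most $C\eps^{-6}$ pairs.
\end{proof}

\section{The diffusion limit for the deterministic map}\label{sec:final}

Consider functions $\Phi_\eps(x_0,\dots,x_N)$, defined on sequences with $d(I_k,I_{k+1})\le1/4$. Call such a family \emph{regular} if it is uniformly bounded and, for $\eps\in E_j$, Lipschitz in $(\eps,x_0,\dots,x_N)$ with constant $CN^2$. Extend it by zero to all other sequences.

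\begin{proposition}\label{prop:transfer}
Let $\Phi_\eps$ be a regular family that does not depend on $W$. For almost every $W$ the following holds. If $\E\,\Phi_\eps(x_0,\dots,x_N)$, computed for the stationary chain, has a limit as $\eps\to0$, then
\[
\widehat\Phi(\eps)=\int_\MM\Phi_\eps(x,F_\eps x,\dots,F_\eps^Nx)\,dx
\]
has the same limit.
\end{proposition}

\begin{proof}
Fix $\eps\in E_j$ and all levels other than $j$. Follow an orbit of $F_\eps$ from a uniform initial point, and reveal the level $j$ coefficients only when they are needed. As long as $\vp_k$ is at least $2\dt$ away from all earlier angles, step $k$ uses only unrevealed coefficients. Its kick then has the law \eqref{kick}. So the orbit can be coupled with the chain. The coupling fails only if a close return occurs or one of the $\eta_\alpha$ used exceeds $j$ in modulus. By Proposition \ref{prop:ret},
\begin{equation}\label{annealed}
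|\E_j\widehat\Phi(\eps)-\E\,\Phi_\eps(x_0,\dots,x_N)|\le C\eps^4+CNe^{-j^2/2}\longrightarrow0 .
\end{equation}

Changing $\xi_{j,\alpha}$ alters only those orbits that meet the support of $\psi_{j,\alpha}$ before time $N$. Since $F_\eps$ preserves volume, they have measure at most $N(2\dt)^n$. So $\widehat\Phi(\eps)$ has differences with $\sum b_\alpha^2\le CN^2\dt^n$. McDiarmid's inequality and \eqref{dim} give
\[
\PP\big(|\widehat\Phi(\eps)-\E_j\widehat\Phi(\eps)|>1/N\big)\le2\exp(-cN^{-4}\dt^{-n})\le e^{-N^3}.
\]
Choose an $e^{-N^2}$-net in each $E_j$, with at most $Ce^{N^2}$ points. By Borel--Cantelli and \eqref{annealed}, almost surely the claim holds as $\eps\to0$ along these nets. By Lemma \ref{lem:cont} with $k=N$, moving $\eps$ to the nearest net point in $E_j$ changes $\widehat\Phi$ by $O(N^{-9})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Items 1 and 2 were proved in Section \ref{sec:GK}. For item 3 take
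\[
\Phi_\eps=\rho(x_0)\,\Upsilon\big((I_{t/\eps^2})_{0\le t\le t_1}\big).
\]
Here $t_1$ is a positive integer, and $\rho$ ranges over a countable set of Lipschitz probability densities that is $L^1$-dense among all densities. The function $\Upsilon$ ranges over a countable set of bounded Lipschitz functions on $C([0,t_1],\T^n)$ that determines weak convergence. These families are regular. By Propositions \ref{prop:chain} and \ref{prop:transfer}, almost surely all the corresponding integrals converge to their values for the diffusion. Approximating the density of $\mu$ in $L^1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
Apply the same two propositions to $\Phi_\eps=|\frac1N\sum_{k<N}f(x_k)-\int f|$, with $f$ in a countable $L^1$-dense set of smooth functions. This gives
\[
\Big\|\frac1N\sum_{k<N}f\circ F_\eps^k-\int f\Big\|_1\longrightarrow0 .
\]
Taking the Birkhoff average is a contraction of $L^1$, and it gives the same result for $f$ and for this finite average. The claim follows for these $f$, and then for all $f$ by density.
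\end{proof}

\appendix
\section{A small ball estimate for martingales}

\begin{lemma}\label{lem:ball}
Let $X_0,\dots,X_{K-1}$ be martingale differences in $\R^n$ with $|X_\nu|\le b$, where $b$ is sufficiently small. Let $0\le D_\nu\le b^2$ be deterministic symmetric matrices. Let $\Omega_0\supset\dots\supset\Omega_{K-1}$ be events, with $\Omega_\nu$ determined before $X_\nu$ is revealed. Assume that on $\Omega_\nu$ the conditional covariance of $X_\nu$ lies between $\frac12D_\nu$ and $\frac32D_\nu$. Then for all $v\in\R^n$ and $\rho>0$,
\[
\PP\Big(\Omega_{K-1}\cap\Big\{\Big|\sum X_\nu-v\Big|\le\rho\Big\}\Big)
\le e^{\rho^2/4}\Big(\det\Big(1+\sum D_\nu\Big)^{-1/16}+Ke^{-1/(8b)}\Big).
\]
\end{lemma}

\begin{proof}
For $0\le\nu\le K$ put
\[
M_\nu=1+\sum_{\nu'\ge\nu}D_{\nu'},\qquad u_\nu(x)=(\det M_\nu)^{-1/16}\exp\big(-\tfrac14M_\nu^{-1}x\cdot x\big).
\]
We claim that on $\Omega_\nu$, for every $x\in\R^n$, the conditional expectation satisfies
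\begin{equation}\label{super}
\E\,u_{\nu+1}(x+X_\nu)\le u_\nu(x)+e^{-1/(8b)} .
\end{equation}
Apply the contraction $M_{\nu+1}^{-1/2}$ to $x$ and $X_\nu$, and transform $D_\nu$ as a covariance. Call the results $x$, $X$ and $D$. We still have $|X|\le b$ and $D\le b^2$.

If $|x|\ge b^{-1/2}$, the left side of \eqref{super} is at most $e^{-1/(8b)}$. Otherwise, $u_{\nu+1}$ is multiplied by $e^w$, where
\[
w=-\tfrac12x\cdot X-\tfrac14|X|^2=O(b^{1/2}).
\]
Let $D'$ be the conditional covariance of $X$. As $b\to0$,
\[
\E e^w\le1-\frac{1-o(1)}4\tr D'+\frac{1+o(1)}8D'x\cdot x\le\exp\Big(-\frac1{10}\tr D+\frac15Dx\cdot x\Big).
\]
On the other hand, the ratio $u_\nu/u_{\nu+1}$ at the same point equals
\[
\det(1+D)^{-1/16}\exp\Big(\frac14D(1+D)^{-1}x\cdot x\Big)\ge\exp\Big(-\frac1{16}\tr D+\frac15Dx\cdot x\Big).
\]
This proves \eqref{super}. Iterating it gives
\[
\E\Big[1_{\Omega_{K-1}}\,u_K\Big(\sum X_\nu-v\Big)\Big]\le u_0(-v)+Ke^{-1/(8b)} .
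\]
Finally, $u_0\le(\det M_0)^{-1/16}$ everywhere, and $u_K\ge e^{-\rho^2/4}$ on the ball of radius $\rho$.
\end{proof}

\begin{thebibliography}{GKMR26}

\bibitem[Arn64]{Arn} V.~I. Arnold. Instability of dynamical systems with several degrees of freedom. \emph{Sov. Math. Doklady} 5, 1964.

\bibitem[AZ16]{AZ} S.~Armstrong and O.~Zeitouni. Local asymptotics for controlled martingales. \emph{Ann. Appl. Probab.} 26, 2016.

\bibitem[BDZ20]{BDZ} A.~Blumenthal, J.~De Simoi and K.~Zhang. Diffusion limit for a slow-fast standard map. \emph{Comm. Math. Phys.} 374, 2020. arXiv:1806.06398.

\bibitem[CG23]{CG} M.~Capi\'nski and M.~Gidea. Arnold diffusion, quantitative estimates and stochastic behavior in the three-body problem. \emph{Comm. Pure Appl. Math.} 76, 2023. arXiv:1812.03665.

\bibitem[CGK17]{CGK} O.~Castej\'on, M.~Guardia and V.~Kaloshin. Random iteration of cylinder maps and diffusive behavior away from resonances. arXiv:1705.09571.

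\bibitem[Chi79]{Chi} B.~V. Chirikov. A universal instability of many-dimensional oscillator systems. \emph{Phys. Rep.} 52, 1979.

\bibitem[Dol05]{Dol} D.~Dolgopyat. Averaging and invariant measures. \emph{Mosc. Math. J.} 5, 2005.

\bibitem[Dua94]{Dua} P.~Duarte. Plenty of elliptic islands for the standard family of area preserving maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11, 1994.

\bibitem[EGH25]{EGH} D.~Elboim, A.~Gloria and F.~Hern\'andez. Diffusivity of the Lorentz mirror walk in high dimensions. arXiv:2505.01341.

\bibitem[EGK20]{EGK} M.~Engel, M.-A. Gkogkas and C.~Kuehn. Homogenization of fully-coupled chaotic fast-slow systems via intermediate stochastic regularization. arXiv:2003.11297.

\bibitem[EK86]{EK} S.~Ethier and T.~Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem[EN00]{EN} K.-J. Engel and R.~Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

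\bibitem[Fre75]{Fre} D.~Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.

\bibitem[GKMR26]{GKMR} M.~Guardia, V.~Kaloshin, P.~Mart\'in and P.~Rold\'an. Stochastic behavior along mean motion resonances in the restricted planar 3-body problem. arXiv:2603.19894.

\bibitem[GKZ15]{GKZ} M.~Guardia, V.~Kaloshin and J.~Zhang. A second order expansion of the separatrix map for trigonometric perturbations of a priori unstable systems. arXiv:1503.08301.

\bibitem[Gor69]{Gor} M.~I. Gordin. The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk SSSR} 188, 1969.

\bibitem[HSY92]{HSY} B.~Hunt, T.~Sauer and J.~Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.} 27, 1992.

\bibitem[KP80]{KP} H.~Kesten and G.~Papanicolaou. A limit theorem for stochastic acceleration. \emph{Comm. Math. Phys.} 78, 1980.

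\bibitem[KZZ15]{KZZ} V.~Kaloshin, J.~Zhang and K.~Zhang. Normally hyperbolic invariant laminations and diffusive behaviour for the generalized Arnold example away from resonances. arXiv:1511.04835.

\bibitem[Lef14]{Lef} R.~Lefevere. Fick's law in a random lattice Lorentz gas. arXiv:1404.5694.

\bibitem[LL92]{LL} A.~Lichtenberg and M.~Lieberman. \emph{Regular and Chaotic Dynamics}. Second edition, Springer, 1992.

\bibitem[McD89]{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem[MS04]{MS} J.-P. Marco and D.~Sauzin. Wandering domains and random walks in Gevrey near-integrable systems. \emph{Ergodic Theory Dynam. Systems} 24, 2004.

\bibitem[Ope26]{OAI} OpenAI. Positive metric entropy for the standard map at large parameters. Preprint, github.com/openai/math, 2026.

\bibitem[PSV77]{PSV} G.~Papanicolaou, D.~Stroock and S.~R.~S. Varadhan. Martingale approach to some limit theorems. In \emph{Duke Turbulence Conference}, Duke Univ. Math. Ser. III, 1977.

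\bibitem[Sli26]{Sli} S.~Slijep\v{c}evi\'c. Positivity of metric entropy of the standard map at large parameters. arXiv:2611.09361.

\bibitem[Sur89]{Sur} Yu.~B. Suris. Integrable mappings of the standard type. \emph{Funct. Anal. Appl.} 23, 1989.

\bibitem[Tre02]{Tre} D.~Treschev. Multidimensional symplectic separatrix maps. \emph{J. Nonlinear Sci.} 12, 2002.

\bibitem[ZF68]{ZF} G.~M. Zaslavskii and N.~N. Filonenko. Stochastic instability of trapped particles and conditions of applicability of the quasi-linear approximation. \emph{Soviet Phys. JETP} 27, 1968.

\end{thebibliography}
\end{document}
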